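\documentclass{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[colorlinks=true, allcolors=red, linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{constants}[thm]{Constants}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\aff}{aff}
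\DeclareMathOperator{\Lip}{Lip}
\newcommand{\Nbr}{\mathrm{Nbr}}
\newcommand{\Near}{\mathrm{Near}}
\newcommand{\Below}{\mathrm{Below}}
\newcommand{\Anc}{\mathrm{Anc}}
\newcommand{\Jump}{\mathrm{Jump}}
\newcommand{\Next}{\mathrm{Next}}
\newcommand{\Seed}{\mathrm{Seed}}
\newcommand{\Ver}{\mathrm{Vert}}

\title[UR and PI in the same ambient space]{Uniformly rectifiable sets extend to sets with Poincar\'e inequality in the same ambient space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a uniformly $d$-rectifiable subset of $\R^n$, or of any Banach space, lies in a uniformly $d$-rectifiable subset of the same space which supports a $(1,1)$-Poincar\'e inequality. The constants do not depend on the ambient space, and for $d\geq 2$ the added measure can be made arbitrarily small at every scale. This improves a theorem of Hyde, Villa and Violo, in which bounded subsets of $\R^n$ are enlarged inside $\R^{n+1}$.
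\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Much of first-order calculus survives on a metric measure space when the measure is doubling and a Poincar\'e inequality holds. This point of view is due to Heinonen and Koskela \cite{HK98}. It underlies both the Sobolev theory of \cite{Sha00,HKST15} and Cheeger's differentiation theorem \cite{Che99}. Recall that a Borel function $g \geq 0$ is an \textit{upper gradient} of $u$ if $\int_\gamma g$ bounds the difference of the values of $u$ at the ends of $\gamma$, for every rectifiable curve $\gamma$.

\begin{defn}
Let $p \in [1,\infty)$. A metric measure space $(Y,\mu)$ supports a (weak) \textit{$(1,p)$-Poincar\'e inequality} if there are $C,\lambda \geq 1$ such that
\begin{equation}\label{e:PI}
\fint_B |u-u_B| \, d\mu \leq C r \left( \fint_{\lambda B} g^p \, d\mu \right)^{1/p}
\end{equation}
for every ball $B$ of radius $r$, every $u$ which is integrable on balls and every upper gradient $g$ of $u$. Here $u_B$ is the mean of $u$ on $B$.
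\end{defn}

Throughout, $d \geq 1$ is an integer. A metric space $Y$ with more than one point is \textit{Ahlfors $d$-regular} if, for some $C_0 \geq 1$,
\[
C_0^{-1} r^d \leq \calH^d(B_Y(y,r)) \leq C_0 r^d \quad \mbox{for all } y \in Y \mbox{ and } 0<r<2\diam(Y).
\]
If in addition $Y$ is complete and $(Y,\calH^d)$ supports a $(1,p)$-Poincar\'e inequality, we call $Y$ a \textit{$d$-regular $p$-PI space}. For subsets of Euclidean space, this condition is closely tied to the following notion of David and Semmes \cite{DS91,DS93}. We state it in the metric form studied in \cite{BHS23}.

\begin{defn}
An Ahlfors $d$-regular space $E$ is \textit{uniformly $d$-rectifiable} if there are $\theta>0$ and $L \geq 1$ with the following property. For all $x \in E$ and $0<r<\diam(E)$ there are a subset $A$ of a ball of radius $r$ in $\R^d$ and an $L$-Lipschitz map $f \colon A \to B_E(x,r)$ with $\calH^d(f(A)) \geq \theta r^d$.
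\end{defn}

Azzam \cite{Azz21} showed that for $2 \leq d<n$ every $d$-regular $d$-PI subset of $\R^n$ is uniformly $d$-rectifiable. A uniformly rectifiable set may be totally disconnected, so a converse has to allow the set to be enlarged. Such a converse was recently found by Hyde, Villa and Violo \cite{HVV26}. They proved that a bounded uniformly $d$-rectifiable set $E \subseteq \R^n$ lies in a $d$-regular $1$-PI subset of $\R^{n+1}$, with constants depending on $n$, $d$ and the constants of $E$.

In their proof the additional coordinate keeps the successive layers of the construction apart. Inside $\R^n$ there may be no room for this: when $d=n-1$ the set $E$ can separate the space, and whatever is added may have to pass through $E$. We show that the additional coordinate is nevertheless unnecessary, and that the ambient space plays no role in the constants.

\begin{thm}\label{t:main}
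Let $X$ be a real Banach space with $d<\dim X \leq \infty$, and let $E \subseteq X$ be closed and uniformly $d$-rectifiable, possibly unbounded. Then there is a closed uniformly $d$-rectifiable set $Z$ with
\[
E \subseteq Z \subseteq X \quad \mbox{and} \quad \diam(Z) \leq C \diam(E)
\]
such that $(Z,\calH^d|_Z)$ supports a $(1,1)$-Poincar\'e inequality. All constants depend only on $d$ and the constants $C_0,\theta,L$ of $E$.

If $d \geq 2$ and $\ve>0$ then, allowing the constants to depend also on $\ve$, one can arrange that
\begin{equation}\label{e:small}
\calH^d\big((Z \setminus E) \cap B(x,r)\big) \leq \ve r^d \quad \mbox{for all } x \in E \mbox{ and } r>0.
\end{equation}
\end{thm}

Closedness is not a restriction, since uniform rectifiability passes to the closure. If $\dim X=d$, the first assertion is trivial: take a ball, or $X$ itself. For $d=1$ the estimate \eqref{e:small} is false in general, because $Z$ is connected while $E$ may consist of two disjoint segments. Taking $X=\ell^\infty$ gives an intrinsic statement.

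\begin{cor}\label{c:metric}
Every complete uniformly $d$-rectifiable metric space embeds isometrically in a uniformly $d$-rectifiable $d$-regular $1$-PI space.
\end{cor}

The proof uses nothing about the model space $\R^d$ beyond its regularity and its Poincar\'e inequality. As a result, it identifies exactly which regular sets can be enlarged, for each exponent $p$.

\begin{defn}\label{d:BP}
An Ahlfors $d$-regular space $E$ has \textit{big pieces of $p$-PI spaces} if there are $\theta>0$ and $L \geq 1$ with the following property. For all $x \in E$ and $0<r<\diam(E)$ there are a $d$-regular $p$-PI space $Y$, with constants independent of $x$ and $r$, a set $A \subseteq Y$ and an $L$-bi-Lipschitz embedding $f \colon A \to B_E(x,r)$ with $\calH^d(f(A)) \geq \theta r^d$.
\end{defn}

\begin{thm}\label{t:BP}
Let $p \in [1,\infty)$, let $X$ be a real Banach space with $\dim X>d$, and let $E \subseteq X$ be closed and Ahlfors $d$-regular. The following are equivalent, quantitatively and with constants independent of $X$.
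\begin{enumerate}
\item $E$ has big pieces of $p$-PI spaces.
\item $E$ is contained in a $d$-regular $p$-PI space $Z \subseteq X$.
\end{enumerate}
In (2) one can take $\diam(Z) \leq C\diam(E)$. If $d \geq 2$ one can also require \eqref{e:small}, with constants depending on $\ve$.
\end{thm}

The spaces $Y$ in Definition \ref{d:BP} need not embed in $X$. Hence Theorem \ref{t:BP} also weakens the hypothesis in Azzam's theorem.

\begin{cor}\label{c:Euclidean}
Let $2 \leq d<n$ and let $E \subseteq \R^n$ be closed and Ahlfors $d$-regular. The following are equivalent.
\begin{enumerate}
\item $E$ is uniformly $d$-rectifiable.
\item $E$ is contained in a $d$-regular $1$-PI subset of $\R^n$.
\item $E$ has big pieces of $d$-PI spaces.
\end{enumerate}
\end{cor}

\subsection{Remarks on the literature}
The closest earlier work is \cite{HVV26}. We keep its general plan, which is to divide the cubes of $E$ into stopping-time regions, join the regions by $d$-dimensional bridges, and pay for the bridges with a Carleson packing condition. The bridges and the proof of the Poincar\'e inequality are different here, and no result of \cite{HVV26} is used.

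For $d=1$ the problem is related to that of enlarging a curve to a quasiconvex set of comparable length. This was done by Jones \cite{Jon90} in the plane and by Azzam and Schul \cite{AS12} in $\R^n$, with no regularity assumption and with constants depending on $n$. Eriksson-Bique \cite{EB19} introduced a thickening construction which enlarges suitable sets to abstract doubling spaces with a Poincar\'e inequality for some exponent. Attaching a graph at Whitney scales, and filling the gaps of a path by iteration, are ideas found in that work.

Averaging over a family of paths goes back to Semmes \cite{Sem96}. Lemma \ref{l:high-codim} is the Harnack chain argument of David, Feneuil and Mayboroda \cite{DFM21}, transferred to Banach spaces. The packing arguments in Section \ref{s:stopping} are of a kind familiar from \cite{DS93}. Theorem \ref{t:main} is reduced to Theorem \ref{t:BP} by means of a theorem of Schul \cite{Sch09}.

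\subsection*{Outline of the proof}
We use cubes on $E$ whose side-lengths decrease by a large factor $M$ from one generation to the next. The big pieces divide the cubes into stopping-time regions, and the cubes at which a region ends or has a hole form a Carleson family (Section \ref{s:stopping}). Near each cube $Q$ of this family we place a point $h_Q$ away from $E$, and we join it to the corresponding points of nearby cubes. The resulting graph is put in general position and its edges are thickened to $d$-dimensional ribbons. The set $Z$ is the union of $E$ and the ribbons.

Two difficulties arise. In codimension one a path between two such points may have to cross $E$. In every codimension the ribbons must be attached to $E$, although none of them touches it. We resolve both by passing the problem to about $N=M^{d-1/2}$ cubes of the next generation. To cross $E$ we use $N$ paths, each of which is interrupted where it comes close to $E$; the gaps are left to the smaller cubes (Section \ref{s:routes}). To attach $h_Q$ to $E$ we join it to the points $h_R$ of $N$ smaller cubes, and then attach those.

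Since $N$ is much smaller than $M^d$, the cubes produced by this recursion still form a Carleson family, and so $Z$ is Ahlfors regular (Section \ref{s:Z}). Since $N$ is much larger than $M^{d-1}$, the errors passed on to the smaller cubes are summable even when $p=1$ (Sections \ref{s:graph-PI} and \ref{s:region-PI}). The estimates are combined in Section \ref{s:global}.

\subsection*{Statement on AI} This article was written by an AI system.

\section{Preliminaries}

\subsection{Notation}
Until the end of the proof of Theorem \ref{t:BP} we fix $p$, $X$ and $E$ as in that theorem, and assume that $E$ has big pieces of $p$-PI spaces. If $E$ is bounded, we rescale so that $\diam(E)=1$. The \textit{data} are $d$, $p$, the regularity constant of $E$ and the constants in Definition \ref{d:BP}. The constants $C$, and those implicit in $\lesssim$ and $\sim$, depend only on the data unless a subscript says otherwise.

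Distances in all spaces are written $|x-y|$. Balls are open, and a ball without a subscript is a ball of $X$. For $z \in X$ put
\[
\delta(z) \coloneqq \dist(z,E).
\]
Complete Ahlfors regular spaces are proper, so this distance is attained. By regularity, if $z \in X$ and $0<s \leq r$, then $E \cap B(z,r)$ is covered by $\lesssim (r/s)^d$ balls of radius $s$.

\subsection{Random points}
For a finite-dimensional subspace $V \subseteq X$, let $\PP_V$ be normalised Lebesgue measure on the unit ball of $V$. All our generic choices are made in subspaces of dimension at most $d+2$. This is why the constants do not depend on $X$.

\begin{lem}\label{l:random}
Let $q=\dim V \leq d+2$, $z \in X$ and $r,s>0$.
\begin{enumerate}
\item If $q>d$, then $\PP_V\{v : \delta(z+rv) \leq s\} \lesssim (s/r)^{q-d}$.
\item If $\Pi \subseteq X$ is an affine subspace of dimension $j<q$, then
\[
\PP_V\{v : \dist(z+rv,\Pi) \leq s\} \lesssim (s/r)^{q-j}.
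\]
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $s \leq r$. Cover $E \cap B(z,3r)$ by $\lesssim (r/s)^d$ balls of radius $s$. If $\delta(z+rv) \leq s$, then $z+rv$ lies in the double of one of them. The vectors $v$ associated with one ball form a set of diameter at most $4s/r$, which has probability at most $(4s/r)^q$. This proves (1). The proof of (2) is the same, since $\Pi \cap B(z,3r)$ is covered by $\lesssim (r/s)^j$ balls of radius $s$.
\end{proof}

\subsection{Christ-David cubes}

\begin{constants}
Let $M$ be a large perfect square, and set
\[
N \coloneqq M^{d-1/2} \quad \mbox{and} \quad \kappa \coloneqq 12L^2.
\]
We assume throughout that $M$ is sufficiently large in terms of the data. Its value is fixed in Constants \ref{c:M}. Until then, every dependence on $M$ is shown.
\end{constants}

We use the following case of \cite[Theorem 2.2]{HyK12}, which is valid for $M \geq 12$.

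\begin{lem}
There are partitions $\calD_k$ of $E$ into Borel sets, for $k \in \Z$, such that $\calD_{k+1}$ refines $\calD_k$ and each $Q \in \calD_k$ has a centre $x_Q \in Q$ with
\[
E \cap B(x_Q,\ell(Q)/6) \subseteq Q \subseteq B(x_Q,\ell(Q)), \quad \mbox{where } \ell(Q) \coloneqq M^{-k}.
\]
\end{lem}

If $E$ is bounded we keep only the generations $k \geq 0$. Let $\calD$ be the family of all cubes. A cube carries its generation with it, and for cubes $R \subseteq Q$ means that $R$ is $Q$ or a descendant of $Q$. We have $\calH^d(Q) \sim \ell(Q)^d$, and hence
\begin{equation}\label{e:count}
\#\{Q \in \calD_k : |x_Q-z| \leq r\} \lesssim (rM^k)^d \quad \mbox{for } z \in X \mbox{ and } r \geq M^{-k}.
\end{equation}

\begin{notation}
For $Q \in \calD_k$ let $B_Q \coloneqq B(x_Q,8\kappa\ell(Q))$ and
\begin{align*}
\Nbr(Q) &\coloneqq \{R \in \calD_k : |x_R-x_Q| \leq \kappa\ell(Q)\},\\
\Near(Q) &\coloneqq \{R \in \calD_{k+1} : |x_R-x_Q| \leq \kappa\ell(Q)\},\\
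\Below(Q) &\coloneqq \{R \in \calD_{k+1} : |x_R-x_Q| \leq 4\kappa\ell(Q)\}.
\end{align*}
\end{notation}

The children of $Q$ belong to $\Near(Q)$. By the triangle inequality,
\begin{equation}\label{e:nested}
\Lambda B_R \subseteq \Lambda B_Q \quad \mbox{for } R \in \Below(Q) \mbox{ and } \Lambda \geq 1.
\end{equation}

\begin{defn}
A family $\calC \subseteq \calD$ is \textit{Carleson}, with constant $C$, if
\[
\sum \{ \ell(Q)^d : Q \in \calC,\ \ell(Q) \leq r,\ B_Q \cap B(z,r) \neq \emptyset \} \leq Cr^d \quad \mbox{for all } z \in X,\ r>0.
\]
\end{defn}

It is enough to check that $\sum_{Q \in \calC,\, Q \subseteq P} \ell(Q)^d \leq C'\ell(P)^d$ for all $P \in \calD$. Indeed, group the cubes according to their ancestor in the first generation with side-length at most $r$, and apply \eqref{e:count}.

\section{Poincar\'e inequalities}

In this section $Z \subseteq X$ is any closed Ahlfors $d$-regular set, $\mu=\calH^d|_Z$, and constants may depend on the regularity constant of $Z$. For a Lipschitz function $u$ on a metric space we write
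\[
\Lip u(y) \coloneqq \limsup_{y' \to y} \frac{|u(y')-u(y)|}{|y'-y|}.
\]
The following is due to Keith \cite[Theorem 2]{Kei03}; see also \cite[Theorem 8.4.2]{HKST15}.

\begin{lem}\label{l:Keith}
A complete metric space with a doubling measure supports a $(1,p)$-Poincar\'e inequality if and only if \eqref{e:PI} holds for all Lipschitz $u$ with $g=\Lip u$. The equivalence is quantitative.
\end{lem}

\begin{notation}\label{n:potential}
Given a Lipschitz function $u \colon Z \to \R$, put $g=\Lip u$ and
\[
D(z,r) \coloneqq r^{1-d/p}\left( \int_{B(z,r)} g^p \, d\mu \right)^{1/p}, \qquad I(z,r) \coloneqq \int_0^r D(z,s) \, \frac{ds}{s}.
\]
\end{notation}

Since $D(z,r) \lesssim D(z,s)$ for $r \leq s \leq 2r$, we have
\begin{equation}\label{e:sum-D}
\sum_{j \geq 0} D(z,r_j) \lesssim I(z,2r_0) \quad \mbox{whenever } r_{j+1} \leq r_j/2 \mbox{ for all } j.
\end{equation}

\begin{lem}\label{l:criterion}
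Suppose that for all Lipschitz $u \colon Z \to \R$ and all $z,z' \in Z$,
\begin{equation}\label{e:pointwise}
|u(z)-u(z')| \lesssim I(z,C|z-z'|)+I(z',C|z-z'|).
\end{equation}
Then $Z$ supports a $(1,p)$-Poincar\'e inequality, quantitatively.
\end{lem}

\begin{proof}
Let $B$ be a ball of radius $r$ centred on $Z$. We may assume $r \leq 2\diam(Z)$. For $s \leq 2Cr$, H\"older's inequality, Fubini's theorem and regularity give
\[
\fint_B D(z,s) \, d\mu(z) \leq \left( \fint_B D(z,s)^p \, d\mu(z) \right)^{1/p} \lesssim s \left( \fint_{(2C+1)B} g^p \, d\mu \right)^{1/p}.
\]
By \eqref{e:pointwise}, $\fint_B |u-u_B| \, d\mu \lesssim \fint_B I(z,2Cr) \, d\mu(z)$. Integrate the display against $ds/s$ and apply Lemma \ref{l:Keith}.
\end{proof}

A \textit{patch of size $\rho$} is a map $\Phi \colon J \to Z$, where $J$ is $[0,1]^d$ or $[-1,1] \times [0,1]^{d-1}$, such that $|\Phi(a)-\Phi(b)| \sim \rho|a-b|$ for all $a,b \in J$.

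\begin{lem}\label{l:patch}
Let $\Phi$ be a patch of size $\rho$ and let $z,z' \in \Phi(J)$. Then \eqref{e:pointwise} holds, and $|u(z)-\fint_J u \circ \Phi| \lesssim I(z,C\rho)$.
\end{lem}

\begin{proof}
Let $z=\Phi(a)$ and $v=u \circ \Phi$, so that $|\nabla v| \lesssim \rho\, g \circ \Phi$ almost everywhere. Let $J' \subseteq J$ be a convex set containing $a$, with diameter $s$ and measure $\gtrsim s^d$. The classical potential estimate \cite[Lemma 7.16]{GT01} and a change of variables give
\[
|v(a)-v_{J'}| \lesssim \int_{J'} \frac{|\nabla v(b)|}{|a-b|^{d-1}} \, db \lesssim \int_{B(z,C\rho s)} \frac{g(w)}{|z-w|^{d-1}} \, d\mu(w) \lesssim I(z,2C\rho s).
\]
In the last step we split the ball into dyadic annuli and used H\"older's inequality and \eqref{e:sum-D}. Taking $J'=J$ proves the second claim. For the first, write $z'=\Phi(a')$ and apply the estimate at both $a$ and $a'$, with $J'=\{b \in J : |b-a| \leq |a'-a|\}$.
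\end{proof}

\section{The stopping-time regions}\label{s:stopping}

In this section we divide the cubes into regions, each modelled on a single PI space, and we identify the cubes from which the construction will start.

\subsection{Roots and regions}
Fix $x_* \in E$, and call $Q$ a \textit{root} if $\dist(x_*,Q) \leq \ell(Q)$. The parent of a root is a root, every cube is contained in a root, and each generation has $\lesssim 1$ roots.

We define \textit{top cubes} and \textit{regions} recursively. A cube which is not a root, but whose parent is a root, is a top cube. Given a top cube $P$, apply Definition \ref{d:BP} to the ball $B_E(x_P,\ell(P)/7)$ and extend the embedding to the closure of its domain. This gives a space $Y$, a compact set $A \subseteq Y$ and an $L$-bi-Lipschitz map $f$ from $A$ onto a set $F \subseteq P$ with $\calH^d(F) \gtrsim \ell(P)^d$. The region with top $P$ is
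\[
S \coloneqq \{Q \subseteq P : Q \cap F \neq \emptyset\}.
\]
We write $Q(S),Y_S,A_S,f_S,F_S$ for $P,Y,A,f,F$. Every cube outside $S$ whose parent lies in $S$ is declared to be a top cube, and the construction continues.

Each cube which is not a root lies in exactly one region. The sets $F_S$ are pairwise disjoint, because a top cube strictly below $Q(S)$ misses $F_S$. Note that any cube $Q$ with $\ell(Q) \leq \ell(Q(S))$ which meets $F_S$ belongs to $S$. Also, $\calH^d(Y_S) \gtrsim \ell(Q(S))^d$ implies $\diam(Y_S) \gtrsim \ell(Q(S))$. So balls of $Y_S$ with radius $r \leq \ell(Q(S))$ have measure $\sim r^d$.

\begin{notation}
For $y \in Y_S$ let $\delta_S(y) \coloneqq \dist(y,A_S)$. For $Q \in S$ choose $a_Q \in A_S$ with $f_S(a_Q) \in Q$, and set
\[
W_Q \coloneqq \{y \in Y_S : \delta_S(y) \geq \ell(Q)/(4M) \mbox{ and } |y-a_Q| \leq 5L\ell(Q)\}.
\]
When $Q=Q(S)$ we omit the second condition.
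\end{notation}

If $f_S(a) \in Q$, then $|a-a_Q| \leq 2L\ell(Q)$. For $Q,R \in S$ we have
\begin{equation}\label{e:transfer}
\begin{split}
|x_Q-x_R| &\leq \ell(Q)+\ell(R)+L|a_Q-a_R|,\\
|a_Q-a_R| &\leq L\big(\ell(Q)+\ell(R)+|x_Q-x_R|\big).
\end{split}
\end{equation}

\begin{lem}\label{l:W}
If $Q,R \in S$, $\ell(R) \leq \ell(Q)$ and $W_Q \cap W_R \neq \emptyset$, then $R \in \Nbr(Q) \cup \Near(Q)$. In particular, the sets $\{W_Q\}_{Q \in S}$ have overlap $\lesssim_M 1$.
\end{lem}

\begin{proof}
We may assume $R \neq Q$, so that $R \neq Q(S)$. A common point $y$ satisfies $\ell(Q)/(4M) \leq \delta_S(y) \leq 5L\ell(R)$. For $M>20L$ this forces $\ell(R) \geq \ell(Q)/M$. If $Q=Q(S)$, then $|x_Q-x_R| \leq \ell(Q)$. Otherwise $|a_Q-a_R| \leq 10L\ell(Q)$, and \eqref{e:transfer} gives $|x_Q-x_R| \leq \kappa\ell(Q)$.
\end{proof}

\subsection{Seeds and anchors}
A cube $Q \in S$ is a \textit{boundary cube} if $\Nbr(Q) \not\subseteq S$. It is \textit{porous} if there is $y \in Y_S$ with
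\[
|y-a_Q| \leq 4L\ell(Q) \quad \mbox{and} \quad \delta_S(y) \geq \ell(Q)/(2M).
\]
For porous $Q$ we fix such a point $y$ and note that
\begin{equation}\label{e:hole}
O_Q \coloneqq B_{Y_S}(y,\ell(Q)/(4M)) \subseteq W_Q \cap B_{Y_S}(a_Q,5L\ell(Q)).
\end{equation}
Let $\Seed$ consist of the roots, the top cubes, the parents of top cubes, the boundary cubes and the porous cubes.

\begin{lem}\label{l:seed}
The family $\Seed$ is Carleson with constant $\lesssim_M 1$.
\end{lem}

\begin{proof}
Fix $P \in \calD$. The roots in $P$ contribute a geometric series. For the top cubes,
\begin{equation}\label{e:tops}
\sum_{Q(S) \subseteq P} \ell(Q(S))^d \lesssim \sum_{Q(S) \subseteq P} \calH^d(F_S) \leq \calH^d(P) \lesssim \ell(P)^d.
\end{equation}
Their parents contribute at most $M^d$ times as much.

If a region $S$ has a cube in $P$, then $Q(S) \subseteq P$ or $P \in S$. By \eqref{e:tops}, it therefore suffices to show that, when $P \in S$, the boundary and porous cubes of $S$ in $P$ contribute $\lesssim_M \ell(P)^d$.

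For porous $Q \subseteq P$, the balls $O_Q$ have measure $\gtrsim_M \ell(Q)^d$ and lie in $B_{Y_S}(a_P,7L\ell(P))$. They have bounded overlap by Lemma \ref{l:W}, which gives the bound for these cubes.

For a boundary cube $Q \subseteq P$, choose $R \in \Nbr(Q) \setminus S$. Then $R \cap F_S=\emptyset$, so every $x \in E \cap B(x_R,\ell(Q)/12)$ satisfies
\[
\ell(Q)/12 \leq \dist(x,F_S) \leq (\kappa+2)\ell(Q).
\]
By this and \eqref{e:count}, these sets have bounded overlap as $Q$ varies. They have measure $\gtrsim \ell(Q)^d$ and lie in $E \cap B_P$, and the bound follows.
\end{proof}

\begin{lem}\label{l:anchors}
If $Q \in S$ is not porous, then $S \cap \Near(Q)$ has at least $N$ elements.
\end{lem}

\begin{proof}
Write $\ell=\ell(Q)$. Each $y \in B_{Y_S}(a_Q,\ell)$ is within $\ell/(2M)$ of some $a \in A_S$. The cube $R$ of side-length $\ell/M$ containing $f_S(a)$ belongs to $S$, and $|y-a_R|<3L\ell/M$. Thus $|a_R-a_Q| \leq 2\ell$, and $R \in \Near(Q)$ by \eqref{e:transfer}. So the balls $B_{Y_S}(a_R,3L\ell/M)$ with $R \in S \cap \Near(Q)$ cover $B_{Y_S}(a_Q,\ell)$. Comparing measures, there are $\gtrsim M^d$ of them, and this is more than $N$ for large $M$.
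\end{proof}

\begin{notation}
If $Q \in S$ is not porous, fix a set $\Anc(Q) \subseteq S \cap \Near(Q)$ of exactly $N$ cubes, the \textit{anchors} of $Q$. For roots and porous cubes put $\Anc(Q) \coloneqq \emptyset$.
\end{notation}

\section{Routes for individual cubes}\label{s:routes}

We now attach to each cube a finite family of discrete paths in $X \setminus E$. Only the Ahlfors regularity of $E$ is used here.

By Lemma \ref{l:random}(1) with $q=d+1$, there is $c_1 \in (0,1)$, depending only on the data, such that every cube $Q$ has a \textit{hub} $h_Q \in X$ with
\[
|h_Q-x_Q| \leq \ell(Q) \quad \mbox{and} \quad \delta(h_Q) \geq c_1\ell(Q).
\]

\begin{notation}
The set $T(Q)$ of \textit{terminals} of $Q$ consists of the hubs $h_R$ with $R \in \Nbr(Q)$. If $\dim X=d+1$, we add to it a maximal $\ell(Q)/10$-separated subset of
\begin{equation}\label{e:thick}
\{y \in X : |y-x_Q| \leq 4\ell(Q) \mbox{ and } \delta(y) \geq 2\ell(Q)\}.
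\end{equation}
\end{notation}

In both cases $\#T(Q) \lesssim 1$, and each $b \in T(Q)$ satisfies $|b-x_Q| \leq 2\kappa\ell(Q)$ and $\delta(b) \geq c_1\ell(Q)$.

\begin{defn}
Let $Q \in \calD_k$. A \textit{$Q$-route to $b$} is a sequence $h_Q=y_0,y_1,\dots,y_n=b$ in $X \setminus E$ in which each step $\{y_{i-1},y_i\}$ is marked as one of the following:
\begin{enumerate}
\item a \textit{link}, which requires $0<|y_{i-1}-y_i| \leq \frac{1}{10}\min\{\delta(y_{i-1}),\delta(y_i)\}$;
\item a \textit{jump through} a cube $R \in \calD_{k+1}$, which requires $y_{i-1},y_i \in T(R)$.
\end{enumerate}
No two jumps may be through the same cube.
\end{defn}

The last requirement can always be met by shortening. If two jumps are through $R$, replace them and all steps between them by a single jump through $R$.

\begin{prop}\label{p:routes}
Let $Q \in \calD$.
\begin{enumerate}
\item For each $b \in T(Q)$ there are $N$ $Q$-routes to $b$, not necessarily distinct, each with $\lesssim 1$ jumps, such that no two of them jump through the same cube.
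\item For each $R \in \Near(Q)$ there is a $Q$-route to $h_R$ with $\lesssim \log M$ jumps.
\end{enumerate}
Each of these routes has $\lesssim_M 1$ points and jumps only through cubes of $\Below(Q)$. Its points $y$ satisfy
\begin{equation}\label{e:route}
|y-x_Q| \leq 3\kappa\ell(Q) \quad \mbox{and} \quad \delta(y) \gtrsim_M \ell(Q).
\end{equation}
\end{prop}

The claim about $\Below(Q)$ follows from \eqref{e:route} and the position of the terminals. For the rest of the section fix $Q \in \calD_k$, and write $\ell=\ell(Q)$ and $\ell'=\ell/M$. By a \textit{target} we mean a point $b$ which lies in $T(Q)$ or equals $h_R$ for some $R \in \Near(Q)$. Every target satisfies $|b-x_Q| \leq 2\kappa\ell$ and $\delta(b) \geq c_1\ell'$.

\subsection{Codimension at least two}

\begin{lem}\label{l:high-codim}
If $\dim X \geq d+2$, then Proposition \ref{p:routes} holds with routes that have no jumps.
\end{lem}

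\begin{proof}
Let $b$ be a target, let $\dim V=d+2$, and let $0<s \leq \rho \coloneqq c_1\ell'/2$. Choose $\lesssim \ell/s$ points $w_i$ which are $s$-dense in the segment $[h_Q,b]$. By Lemma \ref{l:random}(1),
\[
\PP_V\{v : \delta(w_i+\rho v) \leq 2s \mbox{ for some } i\} \lesssim \frac{\ell}{s}\Big(\frac{s}{\rho}\Big)^2 \lesssim \frac{M^2s}{\ell}.
\]
For a suitable $s \sim \ell/M^2$ this probability is less than $1$. So there is $v$ such that $\delta \geq s$ on the polygonal path through $h_Q$, $h_Q+\rho v$, $b+\rho v$ and $b$. Dividing this path into $\lesssim M^2$ steps of length at most $s/10$ gives the route. In (1) we repeat it $N$ times.
\end{proof}

\subsection{Codimension one}
Now let $\dim X=d+1$. We say that a path $\gamma$ \textit{hits} a cube $P \in \calD_{k+1}$ if $\dist(x_P,\gamma) \leq 3\ell'$.

\begin{lem}\label{l:convert}
Let $\gamma \subseteq B(x_Q,(2\kappa+1)\ell)$ be a path from $h_Q$ to a target $b$, made of at most three segments. Then there is a $Q$-route to $b$ with $\lesssim M$ points which satisfies \eqref{e:route} and jumps only through cubes hit by $\gamma$.
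\end{lem}

\begin{proof}
Choose points $h_Q=w_0,\dots,w_n=b$ on $\gamma$, with $n \lesssim M$ and $0<|w_{i-1}-w_i| \leq \ell'/10$. Call $w_i$ \textit{high} if $\delta(w_i) \geq 2\ell'$, and \textit{low} otherwise. For each low point choose $P_i \in \calD_{k+1}$ with $|w_i-x_{P_i}| \leq 3\ell'$, and replace $w_i$ by $h_{P_i}$. The cube $P_i$ is hit by $\gamma$.

The points of $T(Q)$ are high. If $b=h_R$ with $R \in \Near(Q)$, then $b$ is low and we choose $P_n=R$. Thus the endpoints are unchanged. It remains to mark the steps.

Two consecutive high points form a link. If $w_i$ and $w_j$ are consecutive and low, then $|x_{P_i}-x_{P_j}| \leq 7\ell'$, so the step between their hubs is a jump through $P_i$. Suppose finally that they are consecutive, with $w_i$ low and $w_j$ high. Then $w_j$ lies in the set \eqref{e:thick} for the cube $P_i$. So there is $w \in T(P_i)$ with $|w-w_j| \leq \ell'/10$ and $\delta(w) \geq 2\ell'$. We join $w_j$ to $w$ by a link, unless they coincide, and $w$ to $h_{P_i}$ by a jump through $P_i$.

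All points used are within $4\ell'$ of $\gamma$ and have $\delta \geq c_1\ell'$. Shortening the sequence gives the route.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:routes} when $\dim X=d+1$]
Let $\rho=c_1\ell/2$, and let $v$ have law $\PP_X$. For $b \in T(Q)$, and in particular for $b=h_Q$, we have $\delta \geq \rho>3\ell'$ on $[b,b+\rho v]$. Such segments hit no cube.

(1) Let $\gamma_v$ be the polygonal path through $h_Q$, $h_Q+\rho v$, $b+\rho v$ and $b$. If $\gamma_v$ hits $P$, then $x_P-\rho v$ is within $3\ell'$ of a fixed line containing $[h_Q,b]$. By Lemma \ref{l:random}(2),
\begin{equation}\label{e:hit}
\PP_X\{v : \gamma_v \mbox{ hits } P\} \lesssim M^{-d}.
\end{equation}
Only $\lesssim M^d$ cubes can be hit at all, by \eqref{e:count}. Hence the expected number of cubes hit is at most some $C_1 \lesssim 1$, and $\gamma_v$ hits at most $2C_1$ cubes with probability at least $1/2$.

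We choose the paths one at a time. Suppose that fewer than $N$ have been chosen, each hitting at most $2C_1$ cubes. By \eqref{e:hit}, the probability that $\gamma_v$ hits one of these cubes is $\lesssim NM^{-d}=M^{-1/2}$. This is less than $1/2$ for large $M$. So there is a further path which hits at most $2C_1$ cubes, none of them hit before. Once $N$ paths have been chosen, we apply Lemma \ref{l:convert} to each.

(2) Let $\gamma_v$ be the polygonal path through $h_Q$, $h_Q+\rho v$ and $h_R$. The points
\[
w_i(v) \coloneqq \Big(1-\frac{i}{M}\Big)h_R+\frac{i}{M}(h_Q+\rho v), \qquad 1 \leq i \leq M,
\]
are $C\ell'$-dense in its second segment. So the centre of each cube hit is within $C'\ell'$ of some $w_i(v)$, where $C'=C+3$. By \eqref{e:count}, the number of cubes hit is $\lesssim \#\{i : \delta(w_i(v)) \leq C'\ell'\}$. Lemma \ref{l:random}(1) with $r=i\rho/M$ shows that the index $i$ is counted with probability $\lesssim 1/i$. Summing over $i$, we find a path $\gamma_v$ which hits $\lesssim \log M$ cubes, and we apply Lemma \ref{l:convert} to it.
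\end{proof}

\section{Construction of the set \texorpdfstring{$Z$}{Z}}\label{s:Z}

\subsection{The active cubes}
Fix the routes of Proposition \ref{p:routes} for every cube. Using all of them would add infinite measure, so we must select a subfamily.

\begin{notation}
Let $\Jump(Q)$ be the set of cubes through which some route from Proposition \ref{p:routes}(1) jumps. Let $\Next(Q)$ consist of the cubes in $\Jump(Q)$, the anchors of $Q$, and the cubes through which the routes to $h_R$, for $R \in \Anc(Q)$, jump. Thus $\Next(Q) \subseteq \Below(Q)$.
\end{notation}

\begin{constants}\label{c:M}
By Proposition \ref{p:routes} and \eqref{e:count}, there is $K \geq 1$, depending on the data but not on $M$, such that for all cubes $Q$ and $R$,
\begin{equation}\label{e:K}
\begin{gathered}
\#\Jump(Q) \leq KN, \qquad \#\Next(Q) \leq KN\log M,\\
\#\{P \in \calD : R \in \Below(P)\} \leq K.
\end{gathered}
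\end{equation}
We now fix $M$, large enough for all the preceding arguments and such that
\begin{equation}\label{e:M}
KN\log M \leq \tfrac12 M^d \quad \mbox{and} \quad 8K \leq M^{1/2}.
\end{equation}
It depends only on the data, so we stop recording dependence on it.
\end{constants}

Let $\calA_0$ be the union of $\Seed$ and the families $\Below(Q)$ with $Q \in \Seed$. The family $\calA$ of \textit{active cubes} is the smallest family containing $\calA_0$ such that $\Next(Q) \subseteq \calA$ for all $Q \in \calA$.

\begin{lem}\label{l:active}
The family $\calA$ is Carleson with constant $\lesssim 1$.
\end{lem}

\begin{proof}
The family $\calA_0$ is Carleson by Lemma \ref{l:seed}, \eqref{e:count} and \eqref{e:nested}. Fix a ball $B$ of radius $r$. Let $\sigma_k$ be the sum of $\ell(Q)^d$ over those $Q \in \calA \cap \calD_k$ for which $B_Q$ meets $B$, and let $\sigma_k^0$ be the same sum for $\calA_0$. Every cube of $\calA \setminus \calA_0$ lies in $\Next(Q)$ for some active $Q$. So \eqref{e:nested}, \eqref{e:K} and \eqref{e:M} give
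\[
\sigma_{k+1} \leq \sigma^0_{k+1}+\tfrac12\sigma_k.
\]
If $k_0$ is the first generation with $M^{-k_0} \leq r$, then $\sigma_{k_0} \lesssim r^d$ by \eqref{e:count}. Hence $\sum_{k \geq k_0}\sigma_k \leq 2\sigma_{k_0}+2\sum_{k>k_0}\sigma_k^0 \lesssim r^d$.
\end{proof}

An active cube $Q$ \textit{owns} its routes from Proposition \ref{p:routes}(1) and its routes to the hubs of its anchors. If $Q \in \Seed$, it also owns all its other routes from Proposition \ref{p:routes}(2). By the definition of $\calA$, owned routes jump only through active cubes.

Let $\Ver(Q)$ be the set of points on the routes owned by $Q$. Then $\#\Ver(Q) \lesssim 1$ and $T(Q) \subseteq \Ver(Q)$. Moreover,
\begin{equation}\label{e:hubs}
h_R \in \Ver(Q) \quad \mbox{if} \quad
\begin{cases}
Q \in \calA \mbox{ and } R \in \Nbr(Q) \cup \Anc(Q), \mbox{ or}\\
Q \in \Seed \mbox{ and } R \in \Near(Q).
\end{cases}
\end{equation}
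A \textit{vertex} is a point of $\bigcup_{Q \in \calA}\Ver(Q)$. An \textit{edge of $Q$} is a link on a route owned by $Q$. In this way we obtain a countable graph.

\subsection{General position}
Two edges may pass very near each other without meeting, which would spoil the Poincar\'e inequality. We prevent this by moving the vertices slightly.

Call two vertices $y,y'$ \textit{close} if $|y-y'| \leq \frac12\max\{\delta(y),\delta(y')\}$. In that case $\delta(y) \sim \delta(y')$. If $y' \in \Ver(Q)$ is close to $y$, then \eqref{e:route} gives $\ell(Q) \sim \delta(y)$ and $|x_Q-y| \lesssim \delta(y)$. So each vertex is close to $\lesssim 1$ others. Fix a subspace $H \subseteq X$ of dimension $d-1$.

\begin{lem}\label{l:general}
One can assign to each vertex $y$ a point $\hat y$ with $|\hat y-y| \leq \delta(y)/100$ so that the following holds. Let $y_0,\dots,y_j$ be distinct and pairwise close vertices, let $t_0+\dots+t_j=0$, and let $\zeta \in H$. Assume either that $j \leq 2$, or that $j=3$, $\zeta=0$ and $\dim X \geq 3$. Then
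\begin{equation}\label{e:general}
\Big|\sum_i t_i\hat y_i+\zeta\Big| \sim \delta(y_0)\sum_i|t_i|+|\zeta|.
\end{equation}
\end{lem}

\begin{proof}
Let $V=X$ if $\dim X=2$. Otherwise let $V$ be a subspace of dimension $\max\{3,d+1\}$. Enumerate the vertices and choose the points $\hat y$ in order. When $y$ is reached, consider the affine subspaces
\[
\aff(\hat y_1,\hat y_2)+H \quad \mbox{and, if } \dim X \geq 3, \quad \aff(\hat y_1,\hat y_2,\hat y_3),
\]
where the $y_i$ are earlier vertices close to $y$, not necessarily distinct. There are $\lesssim 1$ such subspaces, each of dimension less than $\dim V$. By Lemma \ref{l:random}(2) we can choose $\hat y=y+\delta(y)v/100$, with $v$ in the unit ball of $V$, at distance $\gtrsim \delta(y)$ from all of them.

The upper bound in \eqref{e:general} is clear. We prove the lower bound by induction on $j$, the case $j=0$ being trivial. Let $w=\sum_i t_i\hat y_i+\zeta$, and relabel so that $y_j$ comes last in the enumeration. If $t_j \neq 0$, then $\hat y_j-w/t_j$ lies in one of the subspaces avoided by $\hat y_j$. Hence $|t_j|\delta(y_0) \lesssim |w|$. The vector $w-t_j(\hat y_j-\hat y_0)$ therefore has norm $\lesssim |w|$. It has the same form as $w$ with one vertex fewer, so the induction hypothesis bounds the remaining terms.
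\end{proof}

\subsection{The ribbons}
By John's theorem there is a linear isomorphism $\iota \colon \R^{d-1} \to H$ with $|\iota\xi| \sim |\xi|$ and with $|\iota\xi| \leq 1$ on $[0,1]^{d-1}$. When $d=1$, this cube is a single point of mass one. Let $0<\tau \leq 1/100$ be a small parameter.

\begin{notation}
For a vertex $y$, an edge $e=\{y,y'\}$ and $(t,\xi) \in [0,1] \times [0,1]^{d-1}$, set
\[
\phi_y(\xi) \coloneqq \hat y+\tau\delta(y)\iota\xi \quad \mbox{and} \quad \Phi_{y,y'}(t,\xi) \coloneqq (1-t)\phi_y(\xi)+t\phi_{y'}(\xi).
\]
The \textit{ribbon} of $e$ is $G_e \coloneqq \Phi_{y,y'}([0,1]^d)$. For $Q \in \calA$, let $G(Q)$ be the union of the ribbons of the edges of $Q$. Finally, define
\[
Z \coloneqq E \cup \bigcup_{Q \in \calA} G(Q).
\]
\end{notation}

By the definition of a link,
\begin{equation}\label{e:ribbon-near}
|z-y| \leq \delta(y)/8 \quad \mbox{for } y \in e \mbox{ and } z \in G_e.
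\end{equation}
Together with \eqref{e:route}, this gives
\begin{equation}\label{e:G(Q)}
G(Q) \subseteq B_Q \quad \mbox{and} \quad \delta \sim \ell(Q) \mbox{ on } G(Q).
\end{equation}
Consequently each ball $B(z,\delta(z)/2)$ meets $\lesssim 1$ of the sets $G(Q)$, and hence $\lesssim 1$ ribbons. It follows that the sets $G(Q)$ have bounded overlap and that $Z$ is closed. Also $\diam(Z) \lesssim \diam(E)$.

\begin{lem}\label{l:measure}
For $x \in E$ and $r>0$ we have $\calH^d((Z \setminus E) \cap B(x,r)) \lesssim \tau^{d-1}r^d$, with constant independent of $\tau$.
\end{lem}

\begin{proof}
The ribbon of $\{y,y'\}$ lies in $[\hat y,\hat y']+2\tau\delta(y)\iota([0,1]^{d-1})$. This set is a $C$-Lipschitz image of a box of volume $(2\tau)^{d-1}\delta(y)^d$. Thus $\calH^d(G(Q)) \lesssim \tau^{d-1}\ell(Q)^d$. If $G(Q)$ meets $B(x,r)$, then $\ell(Q) \lesssim r$ and $B_Q$ meets $B(x,r)$, by \eqref{e:G(Q)}. Now apply Lemma \ref{l:active}.
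\end{proof}

\begin{constants}
From now on $\tau$ is fixed, and is small enough in terms of the data for the next lemma to hold. Constants are allowed to depend on it.
\end{constants}

\begin{lem}\label{l:local}
For every edge $\{y,y'\}$, the map $\Phi_{y,y'}$ is a patch of size $\delta(y)$. Moreover, there is $c_2 \gtrsim 1$ such that any $z,z' \in Z$ with $0<|z-z'| \leq c_2\delta(z)$ lie in the image of a single patch.
\end{lem}

\begin{proof}
Let $\{y,y'\}$ and $\{y,y''\}$ be distinct edges. The three vertices are pairwise close. Define $\Psi(t,\xi)$ to be $\Phi_{y,y'}(t,\xi)$ for $t \in [0,1]$, and $\Phi_{y,y''}(-t,\xi)$ for $t \in [-1,0]$. Then
\[
\Psi(t,\xi)=\hat y+t_+(\hat y'-\hat y)+t_-(\hat y''-\hat y)+\tau w(t)\iota\xi,
\]
where $w \sim \delta(y)$ is a $\delta(y)$-Lipschitz function. By \eqref{e:general},
\begin{align*}
|\Psi(t,\xi)-\Psi(t',\xi')| &\sim \delta(y)|t-t'|+\tau|w(t)\xi-w(t')\xi'|\\
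&\sim \delta(y)\big(|t-t'|+|\xi-\xi'|\big).
\end{align*}
So $\Psi$ is a patch. The same computation with one edge proves the first claim.

Now suppose that $0<|z-z'| \leq c_2\delta(z)$, where $c_2 \leq 1/100$. Neither point lies in $E$, so $z \in G_e$ and $z' \in G_{e'}$ for some edges $e,e'$. If the edges share a vertex we are done. Otherwise their four vertices are distinct, and they are pairwise close by \eqref{e:ribbon-near}. Let $\hat e$ and $\hat e'$ be the segments joining the displaced endpoints.

If $\dim X \geq 3$, then \eqref{e:general} gives $\dist(\hat e,\hat e') \geq c\delta(z)$. Hence $|z-z'| \geq (c-C\tau)\delta(z)$, where $c$ and $C$ do not depend on $\tau$. This is impossible when $\tau$ and $c_2$ are small.

If $\dim X=2$, then $d=1$ and the ribbons are the segments $\hat e,\hat e'$ themselves. Up to an absolute factor, we may compute with a Euclidean norm. By \eqref{e:general}, each endpoint of one segment is at distance $\gtrsim \delta(z)$ from the line through the other. The distance between two disjoint segments in the plane is attained at an endpoint of one of them. So, for small $c_2$, the segments meet at a point $z''$. As their lengths are $\lesssim \delta(z)$, they meet at an angle $\gtrsim 1$. The constant speed parametrisation of $[z,z''] \cup [z'',z']$ is then a patch.
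\end{proof}

\begin{lem}\label{l:regular}
The set $Z$ is Ahlfors $d$-regular. If $E$ is uniformly $d$-rectifiable, then so is $Z$, quantitatively.
\end{lem}

\begin{proof}
Let $z \in Z$ and $0<r<2\diam(Z)$, and let $x \in E$ be a nearest point to $z$. If $r \leq \delta(z)/2$, then $Z \cap B(z,r)$ is covered by $\lesssim 1$ images of patches, so it has measure $\lesssim r^d$. Otherwise $B(z,r) \subseteq B(x,3r)$, and the upper bound follows from Lemma \ref{l:measure} and the regularity of $E$.

If $r \leq 2\delta(z)$, then $z$ lies on a ribbon. By Lemma \ref{l:local}, $Z \cap B(z,r)$ contains a bi-Lipschitz image of a $d$-dimensional cube of side $\sim r$. If $r>2\delta(z)$, then $B(z,r)$ contains $B(x,r')$, where $r'=\frac12\min\{r,\diam(E)\} \sim r$. These two cases give both the lower bound and the last assertion.
\end{proof}

\section{Local Poincar\'e inequalities along the ribbons}\label{s:graph-PI}

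It remains to prove \eqref{e:pointwise} for $Z$. By homogeneity we may fix a $1$-Lipschitz function $u \colon Z \to \R$. We put $\mu=\calH^d|_Z$ and use Notation \ref{n:potential}. It is convenient to extend $u$ to a $1$-Lipschitz function on $X$, but $g=\Lip u$ is always computed on $Z$.

\begin{notation}
For a vertex $y$ let
\[
\bar u(y) \coloneqq \int_{[0,1]^{d-1}} u(\phi_y(\xi)) \, d\xi,
\]
so that $|\bar u(y)-u(y)| \leq \delta(y)$. For $Q \in \calA$, let $\omega(Q)$ be the oscillation of $\bar u$ on $T(Q)$, and let $\Omega(Q)$ be its oscillation on $\Ver(Q)$. For $Q \in \calD$ and $\Lambda \geq 1$ put
\[
D_\Lambda(Q) \coloneqq \ell(Q)^{1-d/p}\left(\int_{\Lambda B_Q} g^p \, d\mu\right)^{1/p}.
\]
\end{notation}

The main result of this section says that, after summing over all scales, the jumps cost no more than the links.

\begin{prop}\label{p:energy}
For every ball $B \subseteq X$,
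\[
\sum_{Q \in \calA,\ B_Q \subseteq B} \ell(Q)^{d-p}\,\Omega(Q)^p \lesssim \int_B g^p \, d\mu.
\]
In particular, $\Omega(Q) \lesssim D_1(Q)$ for all $Q \in \calA$.
\end{prop}

We begin with a single link. For $Q \in \calA$ set
\[
\eta(Q) \coloneqq \ell(Q)^{1-d/p}\left(\int_{G(Q)} g^p \, d\mu\right)^{1/p} \leq D_1(Q).
\]

\begin{lem}\label{l:link}
If $\{y,y'\}$ is an edge of $Q$, then
\[
|\bar u(y)-\bar u(y')|+\Big|\bar u(y)-\int_{[0,1]^d} u \circ \Phi_{y,y'}\Big| \lesssim \eta(Q).
\]
\end{lem}

\begin{proof}
Write $\Phi=\Phi_{y,y'}$. Integrating in the variable $t$, we see that each term is at most $\int_{[0,1]^d}|\partial_t(u \circ \Phi)|$. Since $\Phi$ is a patch of size $\sim \ell(Q)$, this is $\lesssim \ell(Q)\int_{[0,1]^d} g \circ \Phi$. H\"older's inequality and a change of variables finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:energy}]
Let $Q \in \calA$. Along a route owned by $Q$, the links change $\bar u$ by $\lesssim \eta(Q)$ in total, and a jump through $R$ changes it by at most $\omega(R)$. Therefore
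\begin{equation}\label{e:Omega}
\Omega(Q) \lesssim \eta(Q)+\sum_{R \in \calA \cap \Below(Q)}\omega(R).
\end{equation}
For a terminal $b$ we can do better, by averaging the bound for $|\bar u(b)-\bar u(h_Q)|$ over the $N$ routes to $b$. No cube is used twice among these routes, so
\[
\omega(Q) \leq C\eta(Q)+\frac{2}{N}\sum_{R \in \Jump(Q)}\omega(R).
\]
Put $\alpha(Q)=\ell(Q)^{d-p}\omega(Q)^p$. Raise the last inequality to the power $p$, and use H\"older's inequality with $\#\Jump(Q) \leq KN$. Since $M^{d-p}/N=M^{1/2-p}$, we get
\begin{equation}\label{e:alpha}
\alpha(Q) \leq C\int_{G(Q)} g^p \, d\mu+4^pK^{p-1}M^{1/2-p}\sum_{R \in \Jump(Q)}\alpha(R).
\end{equation}

Let $\Sigma$ be the sum of $\alpha(Q)$ over the active cubes with $B_Q \subseteq B$. As $u$ is Lipschitz, $\alpha(Q) \lesssim \ell(Q)^d$, and so $\Sigma<\infty$ by Lemma \ref{l:active}. We sum \eqref{e:alpha} over these cubes. By \eqref{e:nested}, every cube $R$ on the right-hand side is again one of them, and by \eqref{e:K} it appears at most $K$ times. Since $p \geq 1$, \eqref{e:M} gives
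\[
(4K)^pM^{1/2-p} \leq (4KM^{-1/2})^p \leq \tfrac12.
\]
The sets $G(Q) \subseteq B$ have bounded overlap, so $\Sigma \leq C\int_B g^p \, d\mu+\Sigma/2$. Hence $\Sigma \lesssim \int_B g^p \, d\mu$. The proposition now follows from \eqref{e:Omega}, whose sum has $\lesssim 1$ terms, by using \eqref{e:nested} and \eqref{e:K} once more.
\end{proof}

\section{Local Poincar\'e inequalities for a single region}\label{s:region-PI}

Next we assign to each cube a number which serves as the mean of $u$ at that location and scale.

\begin{prop}\label{p:means}
There are $\Lambda \lesssim 1$ and real numbers $\{m_Q\}_{Q \in \calD}$ with the following properties.
\begin{enumerate}
\item $|m_Q-u(x_Q)| \lesssim \ell(Q)$ for all $Q$.
\item If $Q$ and $R \in \Nbr(Q) \cup \Near(Q)$ lie in the same region, then $|m_Q-m_R| \lesssim D_\Lambda(Q)$.
\item If $Q \in \calA$, then $|m_Q-\bar u(h_Q)| \lesssim D_\Lambda(Q)$.
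\end{enumerate}
\end{prop}

For a root we put $m_Q \coloneqq \bar u(h_Q)$, and there is nothing to prove. For the rest of the section we fix a region $S$ and write $Y,A,f$ for $Y_S,A_S,f_S$.

\subsection{Extension to the model space}
We extend $u \circ f$ from $A$ to $Y$ by Whitney's method, using the values of $\bar u$ at the hubs. For $Q \in S$ and $y \in Y$ let
\[
\psi_Q(y) \coloneqq \min\Big\{1,\Big(\frac{2M\delta_S(y)}{\ell(Q)}-1\Big)_+\Big\} \cdot \min\Big\{1,\Big(4-\frac{|y-a_Q|}{L\ell(Q)}\Big)_+\Big\},
\]
where the second factor is omitted when $Q=Q(S)$. This function is $C/\ell(Q)$-Lipschitz and supported in $W_Q$. It vanishes identically unless $Q$ is porous or $Q=Q(S)$, so only cubes of $\Seed$ matter. If $Q \neq Q(S)$, then $\delta_S \sim \ell(Q)$ on $W_Q$. By \eqref{e:transfer} and \eqref{e:count}, the supports therefore form a locally finite family in $Y \setminus A$.

We claim that $\sum_Q\psi_Q \geq 1$ on $Y \setminus A$. If $\delta_S(y) \geq \ell(Q(S))/M$, then $\psi_{Q(S)}(y)=1$. Otherwise let $a \in A$ be nearest to $y$, and let $Q$ be the cube containing $f(a)$ with $\ell(Q)/M \leq \delta_S(y)<\ell(Q)$. Then $Q \in S$ and $|y-a_Q| \leq 3L\ell(Q)$, so $\psi_Q(y)=1$.

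We may therefore define
\[
U \coloneqq u \circ f \mbox{ on } A, \qquad U \coloneqq \frac{\sum_{Q \in S \cap \Seed}\bar u(h_Q)\psi_Q}{\sum_{Q \in S \cap \Seed}\psi_Q} \mbox{ on } Y \setminus A,
\]
and, for $Q \in S$,
\[
m_Q \coloneqq \fint_{B_Y(a_Q,\ell(Q))} U \, d\calH^d.
\]

\begin{lem}\label{l:U-Lip}
The function $U$ is $C$-Lipschitz on $Y$.
\end{lem}

\begin{proof}
It is $L$-Lipschitz on $A$. Let $a \in A$ and suppose that $\psi_Q(y) \neq 0$. Then $\ell(Q) \lesssim \delta_S(y) \leq |y-a|$. Also $|a-a_Q| \lesssim |y-a|$; when $Q=Q(S)$, this holds because $\diam(A) \lesssim \ell(Q)$. Hence
\begin{equation}\label{e:U-A}
|\bar u(h_Q)-U(a)| \lesssim |y-a|.
\end{equation}
It follows that $|U(y)-U(a)| \lesssim |y-a|$ for all $y \in Y$. Passing through a point of $A$ nearest to $y$, we obtain the Lipschitz bound for all pairs with $|y-y'| \geq \delta_S(y)/2$.

Suppose that $|y-y'|<\delta_S(y)/2$, and consider the $\lesssim 1$ cubes $Q$ for which $\psi_Q$ is non-zero at $y$ or at $y'$. If $Q(S)$ is the only one, then $U(y)=U(y')$. Otherwise all of them have $\ell(Q) \sim \delta_S(y)$. The functions $\psi_Q$ are then $C/\delta_S(y)$-Lipschitz, and by \eqref{e:U-A} the values $\bar u(h_Q)$ differ by $\lesssim \delta_S(y)$. Since $\sum_Q \psi_Q \geq 1$, we get $|U(y)-U(y')| \lesssim |y-y'|$.
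\end{proof}

\begin{lem}\label{l:U-energy}
Let $Q \in S$, $\lambda \geq 1$ and $B=B_Y(a_Q,\lambda\ell(Q))$. There is $\Lambda \lesssim_\lambda 1$ such that
\[
\int_B (\Lip U)^p \, d\calH^d \lesssim_\lambda \int_{\Lambda B_Q} g^p \, d\mu.
\]
\end{lem}

\begin{proof}
Almost every $a \in A$ is a density point of $A$. At such a point, the regularity of $Y$ gives $\delta_S(y)=o(|y-a|)$ as $y \to a$. Since $U$ is Lipschitz, it follows that $\Lip U(a)=\Lip(U|_A)(a) \leq Lg(f(a))$. As $f$ is bi-Lipschitz, this bounds the integral over $A \cap B$.

Let $y \in B \setminus A$, and let $R$ be a largest cube with $y \in \supp\psi_R$. Then $R \in \Seed$. By Lemma \ref{l:W}, every cube $P$ with $y \in \supp\psi_P$ lies in $\Nbr(R) \cup \Near(R)$. So $|\bar u(h_P)-\bar u(h_R)| \leq \Omega(R)$ by \eqref{e:hubs}, and therefore
\[
\Lip U(y) \lesssim \Omega(R)/\ell(R).
\]
Since $y \in W_R \cap B$, we have $\ell(R) \lesssim_\lambda \ell(Q)$ and $|x_R-x_Q| \lesssim_\lambda \ell(Q)$. The second bound follows from \eqref{e:transfer}, or from $Q \subseteq R$ when $R=Q(S)$. Hence $B_R \subseteq \Lambda B_Q$ for a suitable $\Lambda$. Moreover $\calH^d(W_R \cap B) \lesssim_\lambda \ell(R)^d$, where for $R=Q(S)$ we use $\ell(Q) \leq \ell(R)$. Thus
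\[
\int_{B \setminus A}(\Lip U)^p \, d\calH^d \lesssim_\lambda \sum_{R \in \calA,\ B_R \subseteq \Lambda B_Q}\ell(R)^{d-p}\,\Omega(R)^p,
\]
and Proposition \ref{p:energy} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:means}(1) and (2)]
Part (1) follows from Lemma \ref{l:U-Lip}, because $U(a_Q)=u(f(a_Q))$ and $f(a_Q) \in Q$.

Let $B=B_Y(a_Q,L(\kappa+3)\ell(Q))$. The Poincar\'e inequality on $Y$, in the form of Lemma \ref{l:Keith}, and Lemma \ref{l:U-energy} give $\fint_B|U-U_B| \, d\calH^d \lesssim D_\Lambda(Q)$ for some $\Lambda \lesssim 1$. Consequently
\begin{equation}\label{e:sub-ball}
|m_Q-U_{B'}| \lesssim D_\Lambda(Q) \quad \mbox{for each ball } B' \subseteq B \mbox{ of radius at least } \ell(Q)/(4M).
\end{equation}
By \eqref{e:transfer}, this applies to $B'=B_Y(a_R,\ell(R))$, which proves (2).
\end{proof}

\subsection{Attaching the hubs to \texorpdfstring{$E$}{E}}

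\begin{proof}[Proof of Proposition \ref{p:means}(3)]
For $Q \in S \cap \calA$ put $\beta(Q)=|m_Q-\bar u(h_Q)|$. We first show that, after increasing $\Lambda$,
\begin{equation}\label{e:beta}
\beta(Q) \leq CD_\Lambda(Q)+\frac1N\sum_{R \in \Anc(Q)}\beta(R).
\end{equation}

Suppose that $Q$ is porous. At each point of the ball $O_Q$ from \eqref{e:hole}, the value of $U$ is a convex combination of numbers $\bar u(h_R)$ with $R \in S \cap \Seed$ and $W_R \cap W_Q \neq \emptyset$. By Lemma \ref{l:W}, \eqref{e:hubs} and Proposition \ref{p:energy}, these satisfy
\[
|\bar u(h_R)-\bar u(h_Q)| \leq \Omega(Q)+\Omega(R) \lesssim D_\Lambda(Q).
\]
Together with \eqref{e:sub-ball} for $B'=O_Q$, this gives $\beta(Q) \lesssim D_\Lambda(Q)$.

Suppose that $Q$ is not porous. Each of its $N$ anchors $R$ lies in $S \cap \calA$. By part (2), \eqref{e:hubs} and Proposition \ref{p:energy},
\[
\beta(Q) \leq |m_Q-m_R|+\beta(R)+\Omega(Q) \leq CD_\Lambda(Q)+\beta(R).
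\]
Averaging over the anchors gives \eqref{e:beta}.

We now iterate \eqref{e:beta}. Let $\calC_j$ be the set of chains $Q=Q_0,Q_1,\dots,Q_j$ with $Q_i \in \Anc(Q_{i-1})$ for each $i$, so that $\#\calC_j \leq N^j$. After $j$ steps the remainder is $N^{-j}\sum_{\calC_j}\beta(Q_j)$. By part (1), this is $\lesssim M^{-j}\ell(Q)$. Hence
\[
\beta(Q) \lesssim \sum_{j \geq 0} N^{-j}\sum_{\calC_j} D_\Lambda(Q_j) \leq \sum_{j \geq 0}\Big(N^{-j}\sum_{\calC_j} D_\Lambda(Q_j)^p\Big)^{1/p}.
\]
By \eqref{e:K}, at most $K^j$ chains end at a given cube. The balls $\Lambda B_{Q_j}$ of the distinct final cubes have bounded overlap by \eqref{e:count}, and they lie in $\Lambda B_Q$ by \eqref{e:nested}. Using \eqref{e:M}, we obtain
\[
N^{-j}\sum_{\calC_j} D_\Lambda(Q_j)^p \lesssim \big(KM^{1/2-p}\big)^j D_\Lambda(Q)^p \leq 8^{-j}D_\Lambda(Q)^p.
\]
Summing over $j$ finishes the proof.
\end{proof}

\section{Global Poincar\'e inequalities}\label{s:global}

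We can now compare the numbers $m_Q$ across different regions.

\begin{lem}\label{l:compare}
There is $\Lambda \lesssim 1$ such that $|m_Q-m_R| \lesssim D_\Lambda(Q)$ whenever $R$ is a child of $Q$ or $R \in \Nbr(Q)$.
\end{lem}

\begin{proof}
If the two cubes lie in one region, this is Proposition \ref{p:means}(2). Otherwise both lie in $\Seed$. Indeed, if $R$ is a child of $Q$, then either both are roots or $R$ is a top cube. If $R \in \Nbr(Q)$, then each of the two is a root or a boundary cube. So by \eqref{e:hubs},
\[
|m_Q-m_R| \leq |m_Q-\bar u(h_Q)|+\Omega(Q)+|\bar u(h_R)-m_R|.
\]
Apply Propositions \ref{p:energy} and \ref{p:means}(3), and increase $\Lambda$.
\end{proof}

\begin{prop}\label{p:global}
The estimate \eqref{e:pointwise} holds for all $z,z' \in Z$.
\end{prop}

\begin{proof}
We attach to each $z \in Z$ a point $z^* \in E$ and a scale $s(z)$. If $z \in E$, let $z^*=z$ and $s(z)=0$. Otherwise choose $P \in \calA$ with $z \in G(P)$, and let $z^*=x_P$ and $s(z)=\ell(P)$. In both cases $|z-z^*| \lesssim s(z) \sim \delta(z)$, by \eqref{e:G(Q)}. We claim that
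\begin{equation}\label{e:to-cube}
|u(z)-m_Q| \lesssim I(z,C\ell(Q)) \quad \mbox{whenever } z^* \in Q \mbox{ and } \ell(Q) \geq s(z).
\end{equation}

Consider the cubes $R$ with $z^* \in R \subseteq Q$ and $\ell(R) \geq s(z)$. Each satisfies $D_\Lambda(R) \lesssim D(z,C\ell(R))$. By Lemma \ref{l:compare} and \eqref{e:sum-D}, it follows that $|m_R-m_Q| \lesssim I(z,C\ell(Q))$ for all of them. If $z \in E$, then $m_R \to u(z)$ as $\ell(R) \to 0$ by Proposition \ref{p:means}(1), and \eqref{e:to-cube} follows. If $z \notin E$, take $R=P$ and let $\{y,y'\}$ be an edge of $P$ whose ribbon contains $z$. Then
\[
|u(z)-m_P| \leq |u(z)-\bar u(y)|+\Omega(P)+|\bar u(h_P)-m_P| \lesssim I(z,C\ell(P)).
\]
Here the first term is bounded by Lemmas \ref{l:patch} and \ref{l:link}, and the other two by Propositions \ref{p:energy} and \ref{p:means}(3). This proves \eqref{e:to-cube}. Now let $z \neq z'$.

\medskip
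\noindent\textbf{Case 1.} Suppose that $|z-z'| \leq c_2\delta(z)$. Then \eqref{e:pointwise} follows from Lemmas \ref{l:local} and \ref{l:patch}.

\medskip
\noindent\textbf{Case 2.} Suppose that $|z-z'|>c_2\delta(z)$. Then $\delta(z)+\delta(z') \lesssim |z-z'|$, so
\[
0<s \coloneqq \max\{s(z),s(z'),|z^*-(z')^*|\} \lesssim |z-z'|.
\]
Since $s \leq \diam(E)$, there is a generation $k$ with $s \leq M^{-k}<Ms$. Let $Q,Q' \in \calD_k$ contain $z^*$ and $(z')^*$, respectively. Their centres are at most $3\ell(Q)$ apart, so $Q' \in \Nbr(Q)$. By Lemma \ref{l:compare},
\[
|m_Q-m_{Q'}| \lesssim D_\Lambda(Q) \lesssim I(z,C\ell(Q)).
\]
Combining this with \eqref{e:to-cube}, applied to $z$ and to $z'$, gives \eqref{e:pointwise}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:BP}]
Assume (1). The set $Z$ of Section \ref{s:Z} is closed, contains $E$ and has $\diam(Z) \lesssim \diam(E)$. It is Ahlfors $d$-regular by Lemma \ref{l:regular}. It supports a $(1,p)$-Poincar\'e inequality by Proposition \ref{p:global} and Lemma \ref{l:criterion}. If $d \geq 2$, then Lemma \ref{l:measure} gives \eqref{e:small} once $\tau$ is small in terms of $\ve$ and the data.

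Conversely, if (2) holds, then Definition \ref{d:BP} is satisfied with $Y=Z$, $A=B_E(x,r)$ and $f$ the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Schul \cite[Corollary 1.2]{Sch09} proved that in a uniformly $d$-rectifiable metric space the maps $f$ may be taken to be bi-Lipschitz, with new constants depending only on $d$, $C_0$, $\theta$ and $L$. Since $\R^d$ is a $d$-regular $1$-PI space, $E$ has big pieces of $1$-PI spaces. The set $Z$ constructed above with $p=1$ is uniformly $d$-rectifiable by Lemma \ref{l:regular}. Its other properties were verified in the proof of Theorem \ref{t:BP}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:metric} and \ref{c:Euclidean}]
A complete Ahlfors regular space is separable, so it is isometric to a closed subset of $\ell^\infty$. Thus Corollary \ref{c:metric} follows from Theorem \ref{t:main}.

In Corollary \ref{c:Euclidean}, (1) implies (2) by Theorem \ref{t:main}, and (2) implies (3) by H\"older's inequality and Theorem \ref{t:BP}. If (3) holds, then Theorem \ref{t:BP} with $p=d$ places $E$ in a $d$-regular $d$-PI subset $Z$ of $\R^n$. By Azzam's theorem \cite{Azz21}, $Z$ is uniformly $d$-rectifiable. For Ahlfors regular subsets of $\R^n$, uniform rectifiability is equivalent to the Carleson condition on the squares of the $\beta_1$-numbers \cite{DS91}. This condition passes from $Z$ to its Ahlfors regular subset $E$, which gives (1).
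\end{proof}

\end{document}
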